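\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tf}{\tilde f}

\title[Deformation Finiteness under a Scalar Curvature Bound]{Deformation Finiteness for K\"ahler Manifolds with Scalar Curvature Bounded Below}
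\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a finiteness theorem of Cheeger type in which the only curvature hypothesis is a lower bound on scalar curvature. In every dimension, the compact K\"ahler manifolds with scalar curvature bounded below, bounded Sobolev constant, bounded volume, and no small rational curves of negative canonical degree lie in finitely many deformation classes. The proof rests on an integrability estimate for quasi-plurisubharmonic functions along the K\"ahler-Ricci flow, with constants controlled by entropy and volume. This estimate also gives uniform diameter and non-collapsing bounds for the flow with no upper bound on curvature.
\end{abstract}

\maketitle

\section{Introduction}

Cheeger \cite{Cheeger} showed that bounds on sectional curvature, diameter and volume leave only finitely many diffeomorphism types, and much later work has sought to weaken the curvature hypothesis. A two-sided Ricci bound suffices if the curvature is also bounded in the scale invariant integral norm \cite{AC}, and it suffices by itself in real dimension four \cite{CN}. For K\"ahler manifolds, Dai and Liu \cite{DL} recently proved that a lower Ricci bound is enough in every dimension. The next question is what remains when Ricci curvature is replaced by \textit{scalar} curvature. Volume comparison is then lost, and non-collapsing is expressed through a Sobolev inequality or through Perelman's entropy. Compactness theorems in this setting assume that the lower bounds are close to their Euclidean values \cite{LNN}, or that the metric solves an elliptic equation and has bounded integral curvature \cite{TV,CW}. Some further hypothesis is unavoidable, even for K\"ahler metrics, because one may blow up any number of points.

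We show that small rational curves, such as those created by blowing up, are the \textit{only} obstruction to finiteness.

\begin{Theorem}[Finite Deformation Type]\label{thm:main}
Let $n\geq 2$, $A,V<\infty$ and $a>0$. The compact K\"ahler manifolds $(X,\omega)$ of complex dimension $n$ for which
\begin{enumerate}
\item the scalar curvature satisfies $R\geq -A$,
\item $\|u\|^2_{L^{2n/(n-1)}}\leq A\int_X(|\nabla u|^2+u^2)\,dV$ for all $u\in C^\infty(X)$,
\item $\Vol(X)\leq V$,
\item $\int_\Gamma\omega\geq a$ for every rational curve $\Gamma\subseteq X$ with $K_X\cdot\Gamma<0$,
\end{enumerate}
lie in finitely many complex deformation classes. In particular, they have finitely many oriented diffeomorphism types.
\end{Theorem}

Condition (4) is empty if $K_X$ is nef or if $\pi_2(X)=0$. Among such manifolds, for example, those with a constant scalar curvature K\"ahler metric of bounded scalar curvature, Sobolev constant and volume form finitely many families, with no integral bound on the curvature tensor. For integral K\"ahler classes, Theorem \ref{thm:main} follows from the Koll\'ar--Matsusaka theorem \cite{KM}. Here the class is arbitrary, and $X$ need not be projective.

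We deduce Theorem \ref{thm:main} from the following result, which trades a bound on Perelman's entropy $\mu$ for a lower bound on Ricci curvature.

\begin{Theorem}[Ricci Replacement]\label{thm:replace}
Let $Y,V<\infty$. There exists $D(n,Y,V)<\infty$ such that the following holds. Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$ with
\begin{equation}\label{eq:hyp}
\inf_{0<\tau\leq 1}\mu(g,\tau)\geq -Y,\qquad \Vol(X,g)\leq V,\qquad [\omega]-2\pi c_1(X)\ \text{nef}.
\end{equation}
Then there is a K\"ahler metric $\tilde\omega\in[\omega]-\pi c_1(X)$ with
$$\Ric(\tilde\omega)\geq -40\,\tilde\omega,\qquad \diam(X,\tilde g)\leq D,\qquad \Vol(X,\tilde g)\geq D^{-1}.$$
Consequently, the manifolds satisfying \eqref{eq:hyp} lie in finitely many deformation classes.
\end{Theorem}

The last sentence of Theorem \ref{thm:replace} follows from the theorem of Dai and Liu. Our contribution is the construction of a metric to which their theorem applies.

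\begin{Remark}
None of (2), (3), (4) can be dropped from Theorem \ref{thm:main}. For (3), take products of a fixed flat torus with the finite covers of a fixed hyperbolic curve. For (2), take the same products and shrink the torus until the volume is $1$. For (4), glue copies of the Burns--Simanca metric into a flat torus at $k$ points, at scales much smaller than the distances between the points. These examples play no role in the proofs.
\end{Remark}

The nef condition in \eqref{eq:hyp} says exactly that the K\"ahler-Ricci flow $\omega_t$ starting at $\omega$ exists on $[0,1)$. The metric $\tilde\omega$ solves a twisted K\"ahler-Einstein equation in the class of a time slice, so its Ricci lower bound is automatic. The difficulty is to bound its diameter. The known pluripotential estimates \cite{FGS,GPSS1,GPSS2,GT,Vu} start from uniform integrability of quasi-plurisubharmonic functions, which comes from a fixed background metric or a controlled family. We have no such background, since the manifold itself varies, and the Sobolev inequality directly yields integrability only in $L^p$ for $p<\frac{n}{n-1}$. The main step is to obtain every $p<\infty$ from the flow (Proposition \ref{prop:Lp}).

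This step has two parts. First, because the flow exists for a definite time in \textit{both} directions, its potential is comparable with its own chord in time. We use this to extend a quasi-plurisubharmonic function on one time slice to a family $\Psi_t\leq 0$ for which $v=-\log(1-\Psi_t)$ has bounded time derivative. Second, we study a parabolic Lelong number $N$ of $v$, defined by integration against a conjugate heat kernel. On a shrinking soliton $N$ obeys a Riccati inequality, which forces a bounded $N$ to vanish. On a general flow the same inequality holds up to errors controlled by the entropy, so $N$ is small at most scales. No compactness argument is involved.

The same method gives a priori estimates for the flow itself.

\begin{Theorem}[Uniform Estimates along the Flow]\label{thm:flow}
Let $(X,\omega)$ satisfy \eqref{eq:hyp}, and let $(\omega_t)_{t\in[0,1)}$ be the K\"ahler-Ricci flow starting at $\omega$. Let $\delta,\epsilon>0$, $1\leq p<\infty$ and $t\in[\delta,1-\delta]$. Then
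\begin{enumerate}
\item $\int_X|\psi-\sup_X\psi|^p\,dV_t\leq C(n,Y,V,\delta,p)$ for all $\psi\in\PSH(X,\omega_t)$,
\item $\Vol_{g_t}B(x,t;r)\geq c(n,Y,V,\delta,\epsilon)\,r^{2n+\epsilon}$ for all $x\in X$ and $0<r\leq 1$,
\item $\diam(X,g_t)\leq C(n,Y,V,\delta)$.
\end{enumerate}
In particular, these time slices form a Gromov-Hausdorff precompact family.
\end{Theorem}

Perelman's non-collapsing theorem \cite{Per} requires an upper curvature bound on the ball, whereas (2) does not. For a single flow, diameter estimates are known from \cite{GPSS1}, and Type I estimates from \cite{JS}. The point of Theorem \ref{thm:flow} is that its constants do not depend on the manifold. In complex dimension two, Fluck \cite{Fluck} has proved a local diffeomorphism finiteness theorem for most time slices of a non-collapsed K\"ahler-Ricci flow. Our results are global and hold in all dimensions.

Section \ref{sec:prelim} collects conventions and the results that we quote. Section \ref{sec:soliton} proves averaged soliton identities, and Section \ref{sec:lelong} uses them to control the parabolic Lelong number. Section \ref{sec:Lp} contains the integrability estimate, and Section \ref{sec:noncollapse} converts it into non-collapsing. The three theorems are proved in Section \ref{sec:main}.

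\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All manifolds are compact and connected, and $n$ is the complex dimension. We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $\Ric(\omega)=-dd^c\log\omega^n$. The Riemannian metric associated with $\omega$ is $g=4\operatorname{Re}(g_{i\bar j}dz^i\otimes d\bar z^j)$, which is twice the customary one. With this choice the K\"ahler-Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)$ is the Ricci flow $\partial_tg_t=-2\Ric(g_t)$, and for real functions $u,v$,
$$\Delta u=\tr_\omega dd^cu,\qquad R=\tr_\omega\Ric(\omega),\qquad \nabla u\cdot\nabla v=\operatorname{Re}(u_iv_{\bar i}),\qquad dV=\tfrac{2^n}{n!}\,\omega^n.$$
Subscripts denote covariant derivatives in a frame with $g_{i\bar j}=\delta_{ij}$, and repeated indices are summed. We set $\Box=\partial_t-\Delta$ and $\Box^\ast=-\partial_t-\Delta+R$.

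Perelman's entropy $\mu(g,\tau)$ is the infimum of
$$\mathcal W(g,f,\tau)=\int_X\big(\tau(|\nabla f|^2+R)+f-2n\big)(4\pi\tau)^{-n}e^{-f}\,dV$$
over all $f$ with $\int_X(4\pi\tau)^{-n}e^{-f}dV=1$. It satisfies $\mu(\lambda g,\lambda\tau)=\mu(g,\tau)$. Along a Ricci flow, $\mu(g_t,\tau)\geq\mu(g_s,\tau+t-s)$ for $s\leq t$ \cite{Per}.

\subsection{Setup}

\begin{Definition}
A \textit{$(Y,V)$-flow} is a K\"ahler-Ricci flow $(X,(\omega_t)_{t\in[-5,5]})$ such that $\mu(g_t,\tau)\geq-Y$ and $\Vol(X,g_t)\leq V$ for all $t\in[-5,5]$ and $0<\tau\leq1$.
\end{Definition}

Until Section \ref{sec:main} we work with a fixed $(Y,V)$-flow. Positive constants $C,c$ depend only on $n,Y,V$ and on any parameters displayed, and may change from line to line. The maximum principle gives $R\geq -n/(t+5)$. Hence
\begin{equation}\label{eq:R}
R\geq-n\ \text{ on } X\times[-4,5],\qquad dV_t\leq e^{n(t-s)}dV_s\ \text{ for } -4\leq s\leq t\leq 5.
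\end{equation}

\subsection{Conjugate Heat Kernels}

Fix $(x,t_0)$ with $t_0\in[-3,5]$, and let $\tau=t_0-t\in(0,1]$. We write the conjugate heat kernel based at $(x,t_0)$, and its probability measure, as
$$K(x,t_0;\cdot,t)=(4\pi\tau)^{-n}e^{-f},\qquad d\nu_{x,t_0;t}=K(x,t_0;\cdot,t)\,dV_t.$$
When the base point is understood, $\av{u}$ denotes $\int_Xu\,d\nu_{x,t_0;t}$ and $\|u\|_p$ denotes the $L^p(\nu_{x,t_0;t})$ norm. Both are regarded as functions of $\tau$, and a prime denotes $d/d\tau$. We have $\av{u}'=-\av{\Box u}$. Set
$$w=\tau(2\Delta f-|\nabla f|^2+R)+f-2n,\qquad W=\av{w},\qquad E=\Ric+\nabla^2f-\frac{g}{2\tau}.$$
In complex notation, $E_{i\bar j}=R_{i\bar j}+f_{i\bar j}-g_{i\bar j}/\tau$ and $E_{ij}=f_{ij}$. Perelman's identity \cite[Proposition 9.1]{Per} reads
\begin{equation}\label{eq:perelman}
\Box^\ast(wK)=-2\tau|E|^2K,\qquad\text{so that}\qquad W'=-2\tau\av{|E|^2}.
\end{equation}
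Since $W=\mathcal W(g_t,f,\tau)$, we have $W\geq-Y$. The pointed Nash entropy $\mathcal N=\av f-n$ satisfies $W\leq\mathcal N\leq0$ \cite[Proposition 5.2]{Bam1}. As $W-\mathcal N=\tau\av{|\nabla f|^2+R}-n$, it follows from \eqref{eq:R} that
\begin{equation}\label{eq:gradf}
\tau\av{|\nabla f|^2}\leq 2n,\qquad |\tau\av R|\leq n.
\end{equation}
We use the Poincar\'e inequality of Hein and Naber \cite{HN},
\begin{equation}\label{eq:poincare}
\|u-\av u\|_2^2\leq2\tau\av{|\nabla u|^2},
\end{equation}
and the bounds
\begin{equation}\label{eq:kernel}
K(x,t_0;y,t)\leq C\tau^{-n},\qquad\int_XK(x,t_0;y,t)\,dV_{t_0}(x)\leq e^{n\tau}.
\end{equation}
The first is \cite[Theorem 7.1]{Bam1}, given that $\mathcal N\geq-Y$ and $R\geq-n$. The second follows from \eqref{eq:R} by differentiating in $t_0$. Integrating the first bound in $y$, with $\tau=1$, gives
\begin{equation}\label{eq:vol}
\Vol(X,g_t)\geq c\qquad\text{for }t\in[-4,4].
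\end{equation}

\subsection{Results from K\"ahler Geometry}

The following is Ko\l odziej's estimate \cite{Kol}, in the form given by Guedj and Lu.

\begin{Theorem}[Theorem A in \cite{GL}]\label{thm:GL}
Let $(X,\omega)$ be a compact K\"ahler manifold and $\sigma$ a probability measure on $X$. Suppose that $\int_X|\psi|^{n+1}d\sigma\leq A$ for all $\psi\in\PSH(X,\omega)$ with $\sup_X\psi=0$. Then every bounded $\phi\in\PSH(X,\omega)$ with $(\omega+dd^c\phi)^n=(\int_X\omega^n)\,\sigma$ has $\osc_X\phi$ bounded in terms of $n$ and $A$ alone.
\end{Theorem}

The next two results are used only in Section \ref{sec:main}. Deformation equivalence is the relation generated by pairs of fibers of proper holomorphic submersions over connected complex manifolds.

\begin{Theorem}[Theorem 1.8 in \cite{DL}]\label{thm:DL}
Let $D<\infty$. The compact K\"ahler manifolds of complex dimension $n$ with $\Ric(\omega)\geq-\omega$, diameter at most $D$ and volume at least $D^{-1}$ lie in finitely many deformation classes.
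\end{Theorem}

Let $\overline{\mathrm{NA}}(X)$ be the closed cone generated by the classes of closed positive currents of bidimension $(1,1)$. A real $(1,1)$-class is nef if it is non-negative on this cone \cite{DP}. The cone theorem below was proved by Hacon and P\u aun \cite[Theorem 0.5]{HP}, assuming a characterization of uniruled K\"ahler manifolds that was then established by Ou \cite[Theorem 1.1]{Ou}.

\begin{Theorem}[Cone Theorem]\label{thm:cone}
On a compact K\"ahler manifold $X$ there are at most countably many rational curves $\Gamma_i$, with $0<-K_X\cdot\Gamma_i\leq2n$, such that
$$\overline{\mathrm{NA}}(X)=\overline{\mathrm{NA}}(X)_{K_X\geq0}+\sum_i\mathbb R^+[\Gamma_i].$$
\end{Theorem}

\section{Averaged Soliton Identities}\label{sec:soliton}

In this section and the next, conjugate heat kernels are based at a point $(x,-1)$, so that $t=-1-\tau\in[-2,-1)$. No constant will depend on $x$. Define
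$$\tf=f-\av f,\qquad Z=\tau(\Delta f-|\nabla f|^2)+\tf,$$
$$\cE=\tau^2\av{|E|^2},\qquad\cH=1+\tau^2\av{|\nabla^2f|^2+|\nabla f|^4}.$$
For a function $F$ of $\tau$ and $L\geq1$, we abbreviate
$$\int_{[L]}F\coloneqq\int_{e^{-L}}^1F(\tau)\,\frac{d\tau}{\tau}.$$
The function $Z$ vanishes on a shrinking soliton, and our aim is to show that it is small in $L^2$ at most scales. Lemma \ref{lem:basic} and the $L^1$ estimate in Claim \ref{claim:L1} are versions of estimates of Bamler \cite[Sections 6 and 7]{Bam3}. We include proofs of the averaged forms that we need.

\begin{Lemma}\label{lem:basic}
For all $L\geq1$ and $0<\tau\leq1$,
$$\int_{[L]}\cE\leq C,\qquad\int_{[L]}\cH\leq CL,\qquad\|\tf\|_2\leq C,\qquad\|\tf\|_4^4\leq C\cH.$$
\end{Lemma}

\begin{proof}
The first bound holds because $\tau W'=-2\cE$ and $-Y\leq W\leq0$. Since $\Box R=2|\Ric|^2$, the function $\rho=\tau\av R$ satisfies $\tau\rho'=\rho-2\tau^2\av{|\Ric|^2}$. By \eqref{eq:gradf}, $\int_{[L]}\tau^2\av{|\Ric|^2}\leq CL$. The definition of $E$ then gives $\int_{[L]}\tau^2\av{|\nabla^2f|^2}\leq CL$. Integration by parts yields
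$$\av{|\nabla f|^4}=\av{\operatorname{div}(|\nabla f|^2\nabla f)}\leq C\av{|\nabla^2f|\,|\nabla f|^2},$$
so $\av{|\nabla f|^4}\leq C\av{|\nabla^2f|^2}$. This proves the second bound. The third follows from \eqref{eq:gradf} and \eqref{eq:poincare}. Applying \eqref{eq:poincare} to $\tf^2$, we get
$$\|\tf\|_4^4\leq\|\tf\|_2^4+8\tau\av{\tf^2|\nabla f|^2}\leq C+8\|\tf\|_4^2\,\cH^{1/2},$$
which gives the fourth.
\end{proof}

We have $\av Z=0$ and $\tr E=R+\Delta f-n/\tau$, and the definitions give $w=Z+\tau\tr E+\mathcal N$. Thus $w-W-Z=\tau(\tr E-\av{\tr E})$, and so
\begin{equation}\label{eq:wZ}
\|w-W-Z\|_2\leq C\cE^{1/2},\qquad\|Z\|_2\leq C\cH^{1/2}.
\end{equation}

\begin{Proposition}\label{prop:Z}
For every $\epsilon>0$ and $L\geq1$ we have $\int_{[L]}\|Z\|_2^2\leq\epsilon L+C(\epsilon)$.
\end{Proposition}

\begin{proof}
We first estimate the $L^1$ norm.

\begin{Claim}\label{claim:L1}
For $0<\theta\leq\frac12$ we have $\int_{[L]}\|Z\|_1\leq C(\sqrt\theta\,L+|\log\theta|+\sqrt L)$.
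\end{Claim}

\begin{proof}
Fix $\tau$, and let $u$ solve the heat equation starting at time $t_1=-1-\tau$, with smooth initial data satisfying $|u|\leq1$. The number $\bar u=\av u$ is independent of time. Since $\Box(2(t-t_1)|\nabla u|^2+u^2)\leq0$, we have $|\nabla u|^2\leq\frac{1}{2(t-t_1)}$. At scale $\theta\tau$, \eqref{eq:poincare} therefore gives $\|u-\bar u\|_2^2\leq\frac{\theta}{1-\theta}\leq2\theta$.

By \eqref{eq:perelman}, the derivative of $\av{(u-\bar u)w}$ is at most $2|W'|$ in absolute value. Moreover,
$$\av{(u-\bar u)w}=\av{u(w-W)}=\av{(u-\bar u)(w-W)}.$$
Comparing the scales $\tau$ and $\theta\tau$, and taking the supremum over the initial data, we obtain
$$\|w-W\|_1(\tau)\leq2\big(W(\theta\tau)-W(\tau)\big)+\sqrt{2\theta}\,\|w-W\|_2(\theta\tau).$$
Now integrate against $d\tau/\tau$ over $[e^{-L},1]$. The first term telescopes and contributes at most $2Y|\log\theta|$. By \eqref{eq:wZ} and Lemma \ref{lem:basic}, the second contributes at most $C\sqrt\theta\,(L+|\log\theta|)$. Finally, $\int_{[L]}\|w-W-Z\|_1\leq C\sqrt L$ by the same two results.
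\end{proof}

Write $Q=\Delta f-|\nabla f|^2$, so that $Z=\tau Q+\tf$. With respect to the weight $e^{-f}$ we have $Q=-\bar\partial^\ast\bar\partial f$. The Bochner--Kodaira formula for the $(0,1)$-form $\bar\partial f$ gives
$$\av{Q^2}=\av{f_{ij}f_{\bar i\bar j}+(R_{i\bar j}+f_{i\bar j})f_{\bar i}f_j}=\av{f_{ij}f_{\bar i\bar j}+E_{i\bar j}f_{\bar i}f_j}+\tau^{-1}\av{|\nabla f|^2}.$$
Since $\av{\tf Q}=-\av{|\nabla f|^2}$, it follows that
$$\av{Z\cdot\tau Q}=\tau^2\av{f_{ij}f_{\bar i\bar j}+E_{i\bar j}f_{\bar i}f_j}\leq C\big(\cE+\sqrt{\cE\cH}\big).$$
For $M\geq1$ we have $|\tf|\leq M+\tf^2/M$. By \eqref{eq:wZ} and Lemma \ref{lem:basic},
$$\av{Z\tf}\leq M\|Z\|_1+M^{-1}\|Z\|_2\|\tf\|_4^2\leq M\|Z\|_1+CM^{-1}\cH.$$
Adding these two estimates and integrating, we get
$$\int_{[L]}\|Z\|_2^2\leq C\sqrt L+CM\big(\sqrt\theta\,L+|\log\theta|+\sqrt L\big)+CM^{-1}L.$$
The proposition follows by choosing first $M$ large and then $\theta$ small.
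\end{proof}

\section{Parabolic Lelong Numbers}\label{sec:lelong}

\begin{Definition}\label{def:adm}
A smooth function $v:X\times[-2,-1]\to\mathbb R$ is \textit{admissible} if
$$|\partial_tv|\leq1,\qquad dd^cv\geq\sqrt{-1}\,\partial v\wedge\bar\partial v-\omega_t.$$
\end{Definition}

The model for the second condition is $v=-\log(1-\Psi)$, where $\Psi\leq0$ is quasi-plurisubharmonic. For an admissible $v$ and a base point $(x,-1)$, we set
$$m_x(\tau)=\av v,\qquad N(\tau)=\tau\av{\Delta v}=\tau\av{\nabla v\cdot\nabla f}.$$
We call $N$ the \textit{parabolic Lelong number} of $v$. It governs the growth of $m_x$, since
\begin{equation}\label{eq:mprime}
\tau m_x'=N-\tau\av{\partial_tv}.
\end{equation}

\begin{Lemma}\label{lem:cacc}
If $v$ is admissible, then
$$\tau\av{|\nabla v|^2}\leq C,\qquad\|v-m_x\|_2\leq C,\qquad\tau^2\av{|\nabla v|^2|\nabla f|^2}\leq C\cH.$$
\end{Lemma}

\begin{proof}
Taking the trace in Definition \ref{def:adm} gives $|\nabla v|^2\leq\Delta v+n$. We multiply by $\eta^2$, for a Lipschitz function $\eta$, and integrate by parts to obtain
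$$\int_X|\nabla v|^2\eta^2\,dV_t\leq4\int_X|\nabla\eta|^2\,dV_t+2n\int_X\eta^2\,dV_t.$$
In view of \eqref{eq:gradf}, the choices $\eta=K^{1/2}$ and $\eta=|\nabla f|K^{1/2}$ give the first and third bounds. The second follows from the first by \eqref{eq:poincare}.
\end{proof}

Lemma \ref{lem:cacc} shows that $N$ is bounded, so $m_x$ changes by a bounded amount from one scale to the next. The following proposition improves ``bounded'' to ``arbitrarily small on average''. This is where the full complex Hessian inequality is used.

\begin{Proposition}[Sublogarithmic Growth]\label{prop:growth}
If $v$ is admissible, then for all $\epsilon>0$, $x\in X$ and $L\geq1$,
$$m_x(e^{-L})\geq m_x(1)-\epsilon L-C(\epsilon).$$
\end{Proposition}

\begin{proof}
Let $P=\av{v\tf}=\av{(v-m_x)\tf}$. By Lemmas \ref{lem:basic} and \ref{lem:cacc}, $|P|\leq C$. We show that $P$ satisfies a Riccati type inequality.

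\begin{Claim}\label{claim:P}
We have $\tau P'\geq\tau\av{\tf\,\nabla v\cdot\nabla f}-C\cE^{1/2}-C\tau$.
\end{Claim}

\begin{proof}
The conjugate heat equation reads $\tau\Box f=f-n-w$. Subtracting the average gives $\tau\Box\tf=\tf-(w-W)$. Therefore
$$\tau P'=-\tau\av{\Box(v\tf)}=\tau\av{\tf\Delta v}-\tau\av{\tf\,\partial_tv}-P+\av{v(w-W)}+2N.$$
Two integrations by parts give
$$\tau\av{\tf\Delta v}=\tau\av{\tf\,\nabla v\cdot\nabla f}-N,\qquad N=-\tau\av{v(\Delta f-|\nabla f|^2)}=P-\av{vZ}.$$
Substituting these, we find
$$\tau P'=\tau\av{\tf\,\nabla v\cdot\nabla f}+\av{v(w-W-Z)}-\tau\av{\tf\,\partial_tv}.$$
As $w-W-Z$ has average zero, we may replace $v$ by $v-m_x$ in the middle term. The claim now follows from \eqref{eq:wZ} and Lemmas \ref{lem:basic} and \ref{lem:cacc}.
\end{proof}

\begin{Claim}\label{claim:static}
We have $\tau\av{\tf\,\nabla v\cdot\nabla f}\geq\frac12N^2-\frac12\|Z\|_2^2-C\sqrt{\cE\cH}-C\tau$.
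\end{Claim}

\begin{proof}
Let $\xi=v_if_{\bar i}$, so that $\operatorname{Re}\xi=\nabla v\cdot\nabla f$. Integrating the divergence $\nabla_{\bar j}(v_if_{\bar i}f_je^{-f})$ over $X$ gives
$$\av{v_{i\bar j}f_{\bar i}f_j}=-\av{v_if_{\bar i\bar j}f_j}-\av{\xi(\Delta f-|\nabla f|^2)}.$$
By admissibility, the left side is at least $\av{|\xi|^2}-\av{|\nabla f|^2}$. Multiply by $\tau^2$, take real parts, and use $\tau(\Delta f-|\nabla f|^2)=Z-\tf$. The result is
$$\tau\av{\tf\operatorname{Re}\xi}\geq\tau^2\av{|\xi|^2}+\tau\av{Z\operatorname{Re}\xi}+\tau^2\operatorname{Re}\av{v_if_{\bar i\bar j}f_j}-\tau^2\av{|\nabla f|^2}.$$
The first two terms on the right sum to at least $\frac12\tau^2\av{|\xi|^2}-\frac12\|Z\|_2^2$, and $\tau^2\av{|\xi|^2}\geq N^2$. Since $f_{\bar i\bar j}=E_{\bar i\bar j}$, the third term is at least $-C\sqrt{\cE\cH}$ by the Cauchy--Schwarz inequality and Lemma \ref{lem:cacc}. The last term is at least $-2n\tau$ by \eqref{eq:gradf}.
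\end{proof}

Since $\cH\geq1$, the two claims combine to give
$$N^2\leq2\tau P'+\|Z\|_2^2+C\sqrt{\cE\cH}+C\tau.$$
We integrate this using $|P|\leq C$, Lemma \ref{lem:basic} and Proposition \ref{prop:Z}. For every $\epsilon'>0$ we obtain
$$\int_{[L]}N^2\leq\epsilon'L+C(\epsilon')+C\sqrt L.$$
Taking $\epsilon'=\epsilon^2/4$ and applying the Cauchy--Schwarz inequality, we get $\int_{[L]}|N|\leq\epsilon L+C(\epsilon)$. Integrating \eqref{eq:mprime} completes the proof.
\end{proof}

\begin{Proposition}\label{prop:tail}
Let $v$ be admissible, with $\sup_Xv(\cdot,-1)\geq-A$. Then for every $1\leq p<\infty$,
$$\int_Xe^{-pv(\cdot,-1)}\,dV_{-1}\leq C(p,A).$$
\end{Proposition}

\begin{proof}
The function $h=n+1-\Box v$ is non-negative, and
\begin{equation}\label{eq:duhamel}
m_x(\tau)-v(x,-1)+(n+1)\tau=\int_{-1-\tau}^{-1}\int_Xh\,d\nu_{x,-1;t}\,dt\geq0.
\end{equation}

\begin{Claim}\label{claim:osc}
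We have $m_x(1)\geq-C(A)$ for all $x\in X$.
\end{Claim}

\begin{proof}
By \eqref{eq:duhamel}, there is a point $x$ with $m_x(1)\geq-A-n-1$. It therefore suffices to bound the oscillation of the continuous function $x\mapsto m_x(1)$. By Lemma \ref{lem:cacc}, there is a uniform constant $C_1$ such that every set
$$S_x=\{y\in X\mid|v(y,-2)-m_x(1)|\leq C_1\}$$
has $\nu_{x,-1;-2}(S_x)\geq\frac12$. By \eqref{eq:kernel}, $\Vol_{g_{-2}}(S_x)\geq c$. The sets $S_x$ and $S_{x'}$ are disjoint when $|m_x(1)-m_{x'}(1)|>2C_1$. Since $X$ is connected, the values $m_x(1)$ fill an interval, and this interval has length at most $3C_1V/c$.
\end{proof}

We have $\int_Xh\,dV_t\leq(n+2)V$. Integrating \eqref{eq:duhamel} in $x$ and using the second bound in \eqref{eq:kernel}, we conclude that
$$\Vol_{g_{-1}}\{x\mid v(x,-1)<m_x(\tau)-1\}\leq C\tau.$$
Take $\tau=e^{-L}$, and apply Claim \ref{claim:osc} and Proposition \ref{prop:growth} with $\epsilon=\frac1{2p}$. For all $L\geq1$ this gives
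$$\Vol_{g_{-1}}\Big\{v(\cdot,-1)<-\frac{L}{2p}-C(p,A)\Big\}\leq Ce^{-L},$$
and the proposition follows.
\end{proof}

\section{Integrability of Quasi-Plurisubharmonic Functions}\label{sec:Lp}

So far we have used the flow only backwards from a base point. We now use its existence at later times to produce admissible functions.

\begin{Proposition}[Uniform Integrability]\label{prop:Lp}
For every $1\leq p<\infty$ and every $\psi\in\PSH(X,\omega_0)$ with $\sup_X\psi=0$, we have $\int_X|\psi|^p\,dV_{-1}\leq C(p)$.
\end{Proposition}

\begin{proof}
By decreasing approximation \cite{BK} and Fatou's lemma, we may assume that $\psi$ is smooth. Set $\ell_t=\log(\omega_t^n/\omega_0^n)$ and $\varphi_t=\int_0^t\ell_s\,ds$. Then
\begin{equation}\label{eq:potential}
\omega_t=\omega_0-t\Ric(\omega_0)+dd^c\varphi_t,\qquad\partial_t^2\varphi_t=\partial_t\ell_t=-R\leq n\quad\text{for }|t|\leq4.
\end{equation}
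We compare the flow with its chord. For $|t|\leq4$, define
$$\lambda_t=\frac{4-t}{8}\,\omega_{-4}+\frac{4+t}{8}\,\omega_4,\qquad b_t=\varphi_t-\frac{4-t}{8}\,\varphi_{-4}-\frac{4+t}{8}\,\varphi_4+\frac n2(16-t^2).$$
By \eqref{eq:potential}, $dd^cb_t=\omega_t-\lambda_t$. At each point of $X$, the function $t\mapsto b_t$ is concave and vanishes at $t=\pm4$. It is therefore non-negative, and
\begin{equation}\label{eq:b}
\tfrac12b_0\leq b_t\leq\tfrac32b_0,\qquad|\partial_tb_t|\leq\tfrac12b_t\qquad\text{for }|t|\leq2.
\end{equation}

\begin{Claim}\label{claim:adm}
Let $\psi\leq0$ be a smooth $\omega_0$-plurisubharmonic function with $\min_X(|\psi|+b_0)\leq A$. Then $\int_X(|\psi|+b_0)^p\,dV_{-1}\leq C(p,A)$.
\end{Claim}

\begin{proof}
For $t\in[-2,-1]$, set $\Psi_t=\frac14(\psi+b_0)-b_t$. Then
$$\omega_t+dd^c\Psi_t=\tfrac14(\omega_0+dd^c\psi)+\frac{3-t}{8}\,\omega_{-4}+\frac{3+t}{8}\,\omega_4\geq0.$$
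By \eqref{eq:b},
$$\tfrac14(|\psi|+b_0)\leq-\Psi_t\leq\tfrac54(|\psi|+b_0),\qquad|\partial_t\Psi_t|\leq\tfrac12b_t\leq-\Psi_t.$$
Hence $v=-\log(1-\Psi_t)$ satisfies $|\partial_tv|\leq1$ and
$$dd^cv=\frac{dd^c\Psi_t}{1-\Psi_t}+\sqrt{-1}\,\partial v\wedge\bar\partial v\geq\sqrt{-1}\,\partial v\wedge\bar\partial v-\omega_t.$$
So $v$ is admissible, and $\sup_Xv(\cdot,-1)\geq-\log(1+2A)$. Since $e^{-v}\geq\frac14(|\psi|+b_0)$, the claim follows from Proposition \ref{prop:tail}.
\end{proof}

It remains to find a point at which both $|\psi|$ and $b_0$ are bounded. We begin with $b_0$. The inequality $\partial_t\ell_t\leq n$ gives $\varphi_4\geq4\ell_4-16n$ and $\varphi_{-4}\geq-4\ell_{-4}-16n$. Therefore
$$b_0\leq2\log\frac{\omega_{-4}^n}{\omega_4^n}+24n.$$
At some point the ratio $\omega_{-4}^n/\omega_4^n$ is at most $\Vol(X,g_{-4})/\Vol(X,g_4)$, which is bounded by \eqref{eq:vol}. Thus $\min_Xb_0\leq C$. Applying Claim \ref{claim:adm} to the zero function, we get
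\begin{equation}\label{eq:bL1}
\int_Xb_0\,dV_{-1}\leq C.
\end{equation}

Next, consider $u=\psi-\varphi_t+t\ell_t$ for $t\in[-1,0]$. By \eqref{eq:potential},
$$\partial_tu=-tR,\qquad dd^cu=(\omega_0+dd^c\psi)-\omega_t-t\Ric(\omega_t).$$
It follows that $\Box u=n-\tr_{\omega_t}(\omega_0+dd^c\psi)\leq n$. Also $u(\cdot,0)=\psi$, and
$$u(\cdot,-1)=\psi+\int_{-1}^0tR\,dt\leq\psi+\frac n2.$$
Choose $x_1$ with $\psi(x_1)=0$, and let $\nu=\nu_{x_1,0;-1}$. Then
$$0=u(x_1,0)\leq\int_Xu(\cdot,-1)\,d\nu+n\leq\int_X\psi\,d\nu+\frac{3n}{2}.$$
By \eqref{eq:kernel} we have $d\nu\leq C\,dV_{-1}$, so \eqref{eq:bL1} gives $\int_X(|\psi|+b_0)\,d\nu\leq C$. As $\nu$ is a probability measure, $\min_X(|\psi|+b_0)\leq C$. A second application of Claim \ref{claim:adm} completes the proof.
\end{proof}

\section{Non-Collapsing}\label{sec:noncollapse}

Proposition \ref{prop:Lp} controls every K\"ahler metric in $[\omega_0]$ whose volume form is dominated by $\omega_{-1}^n$. To see this we solve an auxiliary Monge-Amp\`ere equation with a concentrated density, an idea used in \cite{FGS,GPSS1,GT}. This yields a Faber--Krahn inequality, and we pass from it to volume bounds as in \cite{Carron}.

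\begin{Proposition}\label{prop:noncollapse}
Let $\tilde\omega\in[\omega_0]$ be a K\"ahler metric with $\tilde\omega^n\leq B\,\omega_{-1}^n$, and let $q>n$. Then for all $x\in X$ and $0<r\leq1$,
$$\Vol_{\tilde g}B_{\tilde g}(x,r)\geq c(B,q)\,r^{2q},\qquad\diam(X,\tilde g)\leq C(B).$$
\end{Proposition}

\begin{proof}
In this proof, all geometric quantities refer to $\tilde\omega$, and constants may also depend on $B$ and $q$. Let $\sigma=\tilde\omega^n/\int_X\tilde\omega^n$ and $s=q/n>1$. By \eqref{eq:vol}, $\sigma\leq C\,dV_{-1}$.

Let $h>0$ be smooth, with $\int_Xh\,d\sigma=1$ and $\|h\|_{L^s(\sigma)}\leq3$. By Yau's theorem \cite{Yau}, there is a smooth $\phi$ with $\tilde\omega+dd^c\phi>0$ and
\begin{equation}\label{eq:aux}
(\tilde\omega+dd^c\phi)^n=h\,\tilde\omega^n.
\end{equation}
By H\"older's inequality and Proposition \ref{prop:Lp}, the measures $\sigma$ and $h\sigma$ both satisfy the hypothesis of Theorem \ref{thm:GL} for $(X,\omega_0)$, with a uniform constant. So the potentials of $\tilde\omega$ and $\tilde\omega+dd^c\phi$ relative to $\omega_0$ have bounded oscillation. Subtracting them, we get
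\begin{equation}\label{eq:oscphi}
\osc_X\phi\leq C.
\end{equation}

\begin{Claim}\label{claim:FK}
There is a uniform $\delta_0>0$ with the following property. If $\eta$ is a Lipschitz function supported in a compact set $S$ with $0<\sigma(S)\leq\delta_0$, then
$$\int_X\eta^2\,d\sigma\leq C\,\sigma(S)^{1/q}\int_X|\nabla\eta|^2\,d\sigma.$$
\end{Claim}

\begin{proof}
Choose a smooth function $0\leq\chi\leq1$ with $\chi=1$ on $S$ and $\int_X\chi\,d\sigma\leq2\sigma(S)$. Set $M=\sigma(S)^{-1/s}$, so that $\|M\chi\|_{L^s(\sigma)}\leq2$. Then
$$h=\frac{1+M\chi}{\int_X(1+M\chi)\,d\sigma}$$
satisfies $\|h\|_{L^s(\sigma)}\leq3$, and $h\geq M/3$ on $S$. Let $\phi$ solve \eqref{eq:aux}. The arithmetic-geometric mean inequality gives $n+\Delta\phi\geq n(M/3)^{1/n}$ on $S$. We choose $\delta_0$ so that $(M/3)^{1/n}\geq2$. Then $\Delta\phi\geq c\,\sigma(S)^{-1/q}$ on $S$.

By \eqref{eq:oscphi}, the function $G=1+\sup_X\phi-\phi$ takes values in $[1,C]$. Therefore
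$$c\,\sigma(S)^{-1/q}\int_X\eta^2\,d\sigma\leq\int_X\frac{-\Delta G}{G}\,\eta^2\,d\sigma=\int_X\Big(2\eta\,\nabla\eta\cdot\frac{\nabla G}{G}-\eta^2\frac{|\nabla G|^2}{G^2}\Big)d\sigma\leq\int_X|\nabla\eta|^2\,d\sigma,$$
as required.
\end{proof}

Fix $x$, and let $\Theta(r)=r^{-2q}\sigma(\overline{B}(x,r))$. Suppose that $r\leq1$ and $\Theta(r)\leq\delta_0$. Claim \ref{claim:FK}, applied to $\eta=\max\{r-d(x,\cdot),0\}$, gives
$$\frac{r^2}{4}\,\sigma(\overline B(x,r/2))\leq C\,\sigma(\overline B(x,r))^{1+1/q}.$$
That is, $\Theta(r/2)\leq C_2\,\Theta(r)^{1+1/q}$ for a uniform constant $C_2$. Let $\kappa=\min\{\delta_0,C_2^{-q}\}$. If $\Theta(r)\leq\kappa$ for some $r\leq1$, then by induction $\Theta(2^{-k}r)\leq\kappa$ for all $k$. This is impossible, because $2q>2n$ forces $\Theta(r)\to\infty$ as $r\to0$.

Hence $\Theta>\kappa$ on $(0,1]$, and the volume estimate follows from \eqref{eq:vol}. Taking $q=n+1$, we see that $X$ contains at most $\kappa^{-1}$ disjoint unit balls, which bounds the diameter.
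\end{proof}

\begin{Proposition}\label{prop:twisted}
There is a K\"ahler metric $\tilde\omega\in[\omega_0]$ with
$$\Ric(\tilde\omega)\geq-\tilde\omega,\qquad\diam(X,\tilde g)\leq C,\qquad\Vol(X,\tilde g)\geq c.$$
\end{Proposition}

\begin{proof}
With $\ell_t$ as in Section \ref{sec:Lp}, consider the volume form $\Omega=\exp\big(\int_{-1}^0\ell_t\,dt\big)\,\omega_0^n$. It satisfies
$$-dd^c\log\Omega=\int_{-1}^0\Ric(\omega_t)\,dt=\omega_{-1}-\omega_0.$$
By the theorem of Aubin and Yau \cite{Aubin,Yau}, there is a K\"ahler metric $\tilde\omega=\omega_0+dd^c\phi$ with $\tilde\omega^n=e^\phi\Omega$. Thus
$$\Ric(\tilde\omega)=\omega_{-1}-\tilde\omega\geq-\tilde\omega.$$
The function $F=\log(\tilde\omega^n/\omega_{-1}^n)$ satisfies $dd^cF=\Ric(\omega_{-1})-\omega_{-1}+\tilde\omega$. At a maximum point of $F$, \eqref{eq:R} gives $\tr_{\omega_{-1}}\tilde\omega\leq n-R(\cdot,-1)\leq2n$, and so $e^F\leq2^n$ there. Hence $\tilde\omega^n\leq2^n\omega_{-1}^n$ on $X$. The diameter bound follows from Proposition \ref{prop:noncollapse}, and the volume bound from \eqref{eq:vol}.
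\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

Suppose that $(X,\omega)$ satisfies \eqref{eq:hyp}. The class $[\omega]-2\pi t\,c_1(X)$ is K\"ahler for $0\leq t<1$, so the K\"ahler-Ricci flow $\omega_t$ starting at $\omega$ exists on $[0,1)$ by the theorem of Tian and Zhang \cite{TZ}.

\begin{Lemma}\label{lem:rescale}
Let $\delta>0$, $t_\ast\in[\delta,1-\delta]$ and $\lambda=20/\delta$. Then $\hat\omega_s=\lambda\,\omega_{t_\ast+s/\lambda}$, for $s\in[-5,5]$, is a $(Y,V')$-flow with $V'=V'(n,Y,V,\delta)$.
\end{Lemma}

\begin{proof}
The times $t_\ast+s/\lambda$ lie in $[0,1-\frac\delta2]$. For $t$ in this interval and $0<\tau\leq\frac\delta2$, monotonicity gives $\mu(g_t,\tau)\geq\mu(g_0,t+\tau)\geq-Y$. After scaling, this is the required entropy bound.

Let $V_t=\Vol(X,g_t)$, and let $\bar R_t$ be the average scalar curvature. Testing $\mathcal W$ on a constant function, with $\tau=\frac\delta2$, gives
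$$\tau\bar R_t+\log V_t-n\log(4\pi\tau)-2n\geq-Y.$$
Therefore $\frac{d}{dt}\log V_t=-\bar R_t\leq\frac2\delta\big(\log V_t+C(n,Y,\delta)\big)$. Gronwall's inequality bounds $V_t$ on $[0,1-\frac\delta2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Apply Lemma \ref{lem:rescale} with $t_\ast=t$. By \eqref{eq:R}, the rescaled flow satisfies $\hat\omega_0^n\leq e^n\hat\omega_{-1}^n$. So Proposition \ref{prop:Lp} gives (1), and Proposition \ref{prop:noncollapse}, with $\tilde\omega=\hat\omega_0$ and $2q=2n+\epsilon$, gives (2) and (3), after scaling back. By (2) and the volume bound, the number of disjoint balls of any fixed radius is uniformly bounded. Precompactness then follows from (3) and Gromov's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:replace}]
Apply Lemma \ref{lem:rescale} with $t_\ast=\delta=\frac12$, so that $\lambda=40$. Proposition \ref{prop:twisted} gives a K\"ahler metric $\omega'$ in the class $40([\omega]-\pi c_1(X))$ with $\Ric(\omega')\geq-\omega'$. Its diameter is bounded above, and its volume below, in terms of $n,Y,V$. We take $\tilde\omega=\omega'/40$. The finiteness statement is Theorem \ref{thm:DL} applied to $(X,\omega')$.
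\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check that a fixed multiple of $\omega$ satisfies \eqref{eq:hyp}. Let $0<\tau\leq1$, and let $u^2=(4\pi\tau)^{-n}e^{-f}$ have integral $1$. Write $I=\int_X|\nabla u|^2\,dV$. By Jensen's inequality and (2),
$$\int_Xu^2\log u^2\,dV\leq n\log\|u\|^2_{L^{2n/(n-1)}}\leq n\log\big(A(I+1)\big).$$
Together with (1), this gives
$$\mathcal W(g,f,\tau)\geq4\tau I-A\tau-n\log\big(4\pi A\tau(I+1)\big)-2n\geq-Y(n,A).$$

Next, let $t_0=\min\{1,\frac{a}{4\pi n}\}$ and $\alpha=[\omega]-2\pi t_0c_1(X)$. The class $\alpha$ is non-negative on $\overline{\mathrm{NA}}(X)_{K_X\geq0}$. On each curve $\Gamma_i$ of Theorem \ref{thm:cone}, hypothesis (4) gives $\alpha\cdot\Gamma_i\geq a-4\pi nt_0\geq0$. Hence $\alpha$ is nef.

It follows that $t_0^{-1}\omega$ satisfies \eqref{eq:hyp}, with constants $Y(n,A)$ and $t_0^{-n}V$. Theorem \ref{thm:replace} gives finitely many deformation classes. By Ehresmann's theorem, deformation equivalent manifolds are diffeomorphic as oriented manifolds.
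\end{proof}

\end{document}
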